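\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\mf}{\mathfrak}
\newcommand{\mr}{\mathrm}
\newcommand{\Gmot}{G_{\mathrm{mot}}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\MT}{MT}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\res}{res}

\begin{document}
\title{Quasi-split motivic Galois groups and triality}
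\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every absolutely simple quasi-split adjoint group over $\Q$ that is a Mumford--Tate group, and is not of type $E_6$, is the Mumford--Tate group and the connected motivic Galois group of a pure motive. The triality groups of all totally real cubic fields arise in a single family of surfaces.
\end{abstract}

\maketitle

\section{Introduction}
Patrikis \cite{Pa}, building on work of Green, Griffiths and Kerr \cite{GGK}, determined which reductive groups over $\Q$ are Mumford--Tate groups of polarizable Hodge structures. He raised the hope that the same list describes the motivic Galois groups of pure motives over $\CC$. This note confirms that hope for all absolutely simple quasi-split adjoint groups outside type $E_6$. We do not settle type $E_6$, nor the question for general groups.

If one asks only for a given Dynkin type, as Serre did \cite[8.8]{Se1}, the problem has been solved. The exceptional types are due to Dettweiler--Reiter \cite{DR}, Yun \cite{Yun}, Guralnick--L\"ubeck--Yu and F{\ae}rgeman \cite{GLY, Fa}, Boxer et al.\ \cite{B+}, and Kr\"amer--Litt--Maculan \cite{KLM}. The question of \cite{Pa} concerns every rational form, and in types $A$, $D$ and $E_6$ even the quasi-split forms of a given rank are infinite in number. Abelian varieties account for type $A$. The new content of our main theorem lies in type $D_n$, $n \geq 4$, where the quasi-split groups have no Shimura varieties. Among these groups are the triality forms of $\Spin_8$, one for each totally real cubic field, and we know of no earlier construction of motives for them. We find them all in the second cohomology of double covers of Fano surfaces of cubic threefolds. For these motives we also prove the Hodge conjecture in all tensor powers, so the triality groups are motivic Galois groups in Grothendieck's original sense.

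The method is to find one family whose monodromy group contains all the desired rational forms, and which varies enough for each of them to be the group of a Noether--Lefschetz locus. It rests on the density theorem for Hodge loci of Khelifa--Urbanik \cite{KU} (see also \cite{BKU, ES}), and on Kr\"amer's discovery \cite{Kr} of an $E_6$-structure attached to the Fano surface. The closest earlier work is \cite{KLM}, which shows that the cohomology of the Fano surface, twisted by a character of large order, has monodromy $E_6$. We use certain characters of order two, for which the group is $F_4$.\footnote{Order two was left open in the first version of \cite{KLM} and is treated in a later one, so we claim no priority for the computation of this monodromy group. We include a proof because we also need the rank of the period map and the algebraicity of the defining tensors.}

\section{Setup and statement of the theorems}
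By a motive we mean a pure motive over $\CC$, with rational coefficients, in the sense of Andr\'e \cite{An2}. We use the same letter for a motive $V$ and its Betti realization. Its Mumford--Tate group $\MT(V)$ lies in the identity component of its motivic Galois group $\Gmot(V) \subset \mr{GL}(V)$.

Let $S$ be a smooth connected quasi-projective variety. A \emph{family of motives} over $S$ is a direct summand $\mathbb{V}$ of a sum of local systems $R^i f_* \Q(j)$, with $f$ smooth and projective, cut out by an idempotent that is motivated in each fibre. Its \emph{period dimension} is the generic rank of its period map. Its \emph{monodromy group} $H$ will always mean the identity component of the Zariski closure of the image of $\pi_1(S)$. This is a semisimple $\Q$-group, non-trivial if the period dimension is positive. For very general $s$, the group $H$ is a normal subgroup both of $\MT(\mathbb{V}_s)$ \cite[Theorem 1]{An1} and of $\Gmot(\mathbb{V}_s)$ \cite[Th\'eor\`eme 5.2]{An2}.

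\begin{defn}
A connected reductive $\Q$-group $G$ is \emph{motivic} if there is a motive $V$ with $\MT(V) = \Gmot(V)^0 \cong G$. An adjoint group \emph{occurs in a family} if it is the adjoint group of the monodromy group of a family of motives.
\end{defn}

\begin{lemma}\label{family}
A product of adjoint groups that occur in families occurs in a family. A group that occurs in a family is motivic.
\end{lemma}
\begin{proof}
For the first claim, take the external direct sum over the product of the bases. For the second, let $s$ be very general. Then $\mf{h} = \mr{Lie}(H) \subset \End(\mathbb{V}_s)$ is stable under $\Gmot(\mathbb{V}_s)$, so it is a motive, and
\[
H^{ad} \subset \MT(\mf{h}) \subset \Gmot(\mf{h})^0 \subset \Aut(\mf{h})^0 = H^{ad}. \qedhere
\]
\end{proof}

\begin{thm}\label{main}
Let $G$ be a product of absolutely simple quasi-split adjoint groups over $\Q$, none of type $E_6$. The following are equivalent:
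\begin{enumerate}
\item $G_{\RR}$ has a compact maximal torus;
\item $G$ is the Mumford--Tate group of a polarizable rational Hodge structure;
\item $G$ is motivic;
\item $G$ occurs in a family.
\end{enumerate}
\end{thm}

The equivalence of (1) and (2) is in \cite{GGK, Pa}, and $(4) \Rightarrow (3) \Rightarrow (2)$ is clear from Lemma \ref{family}. We must prove $(1) \Rightarrow (4)$, and we may assume that $G$ is simple. For the triality groups we prove more, and the statement needs some classical geometry.

\begin{notation}\label{cubic}
Let $Y \subset \PP^4$ be a smooth cubic threefold. We use the following objects and facts, for which the basic reference is \cite{CG}.
\begin{itemize}
\item $F$ is the surface of lines on $Y$. It has topological Euler characteristic $27$, and $\chi(\mathcal{O}_F) = 6$.
\item $A$ is the intermediate Jacobian of $Y$, a principally polarized abelian fivefold. It is the Albanese variety of $F$, and $F$ embeds in it. The map $\pi_1(F) \to \pi_1(A)$ is surjective with finite kernel \cite{Co}.
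\item The difference map $\partial \colon F \times F \to A$ is generically finite onto a symmetric theta divisor $\Theta$. The only singular point of $\Theta$ is $0$, a triple point with projectivized tangent cone $Y$ \cite{Be2}.
\item $\Lambda = H^1(A, \Z) = H^1(F, \Z) \cong H^3(Y, \Z)$, with its unimodular alternating form $\langle\ ,\ \rangle$. We identify $A[2]$ with $\Lambda/2\Lambda$.
\item $\eta$ is a non-zero point of $A[2]$ \emph{lying on $\Theta$}. It defines a rank one $\Q$-local system $L$ of order two on $A$, and an \'etale double cover $\widetilde{F} \to F$.
\item $V = V(Y, \eta) = H^2(F, L)(1)$ is the anti-invariant part of $H^2(\widetilde{F}, \Q(1))$. It is a motive of weight zero, polarized up to sign by the cup product.
\end{itemize}
\end{notation}

For a cubic field $E$, let $\Spin_8^E$ be the quasi-split simply connected group of type $D_4$ for which $\mr{Gal}(\Qb/\Q)$ permutes the three outer vertices of the Dynkin diagram as it permutes the embeddings of $E$.

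\begin{thm}\label{triality}
Let $E$ be any totally real cubic field. There are pairs $(Y, \eta)$, with $Y$ ranging over an analytically dense subset of the moduli space, such that $V = V(Y, \eta)$ has the following properties.
\begin{enumerate}
\item $\MT(V) = \Gmot(V) \cong \Spin_8^E$.
\item Every Hodge class in every tensor power of $V$ is algebraic.
\item The divisor classes in $V$ span a subspace of dimension $3$. Its orthogonal complement is a simple Hodge structure with Hodge numbers $(6, 12, 6)$ and endomorphism algebra $E$.
\item $V$ is a very general fibre of a family of such motives with monodromy group $\Spin_8^E$.
\end{enumerate}
\end{thm}

\section{Explaining the theorems}\label{explaining}
We first make condition (1) of Theorem \ref{main} explicit. An absolutely simple quasi-split adjoint group is determined by its Dynkin diagram and the Galois action on it. It has a compact maximal torus over $\RR$ exactly when complex conjugation acts by the opposition involution. This gives the following list.
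\begin{itemize}
\item The split groups of types $A_1$, $B_n$, $C_n$, $G_2$, $F_4$, $E_7$ and $E_8$.
\item In types $A_n$ ($n \geq 2$), $D_n$ ($n$ odd) and $E_6$, one group for each imaginary quadratic field.
\item In type $D_n$ ($n$ even), the split group and one group for each real quadratic field.
\item In type $D_4$, also one group for each totally real cubic field.
\end{itemize}
The groups of type $D_n$, $n \geq 4$, on this list have real Lie algebra $\mf{so}(n,n)$ or $\mf{so}(n+1, n-1)$. None of them is of Hermitian type, so none is the group of an abelian motive.

It may seem surprising that one family of surfaces has members with real multiplication by every totally real cubic field. The reason, as the proof will show, is that $V$ is always an exceptional Jordan algebra, whose product is a morphism of Hodge structures. The divisor classes therefore form a subalgebra. Asking for one divisor class besides the unit imposes $h^{2,0} = 6$ conditions, and the family has period dimension $7$. The square of the new class is then a further divisor class, obtained at no cost. Together with the unit they span a cubic algebra, whose pointwise stabilizer in $F_4$ is a form of $\Spin_8$.

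Serre's question was posed over number fields, and specialization gives the corresponding result there.

\begin{cor}
Let $E$ be a totally real cubic field and $\ell$ a prime. There is a pair $(Y, \eta)$ over a number field $K$ such that $\Gmot(V) \cong \Spin_8^E$, and such that the image of $\mr{Gal}(\overline{K}/K)$ acting on $V \otimes \Q_\ell$ has Zariski closure $\Spin_8^E \otimes \Q_\ell$.
\end{cor}
\begin{proof}
The pairs $(Y, \eta)$ and their double covers are parametrized by a variety $S$ defined over $\Qb$ (see \S\ref{pftriality}). Let $Z \subset S$ be the base of a family as in Theorem \ref{triality}(4), let $z \in Z$ be very general, and put $M = \MT(V_z)$. The smallest $\Qb$-subvariety $Z_1$ of $S$ containing $z$ contains $Z$, so it has positive period dimension. Choose finitely many algebraic tensors on $V_z$ with common stabilizer $M$. They spread out over a smooth connected $\Qb$-variety $U$ that is \'etale over $Z_1$ and has a point above $z$. The generic Mumford--Tate group over $U$ is then $M$. So is the monodromy group, being a non-trivial connected normal subgroup.

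Descend $U$, the family and the cycles to a number field. The arithmetic fundamental group of $U$ then acts through a Zariski dense subgroup of $M(\Q_\ell)$. By Serre's form of Hilbert irreducibility \cite[\S 10.6]{Se2}, the Galois group of some closed point $u$ has the same image. The identity component of its Zariski closure lies in $\Gmot(V_u) \otimes \Q_\ell$, and $\Gmot(V_u) \subset M$, so $\Gmot(V_u) = M$.
\end{proof}

\begin{rmk}
To treat type $E_6$ in the same way, one would need families of large period dimension whose monodromy groups contain the outer forms of $E_6$ for all imaginary quadratic fields. We do not have such families. The groups of type $E_6$ obtained in \cite{KLM} from characters of large order are restrictions of scalars from real cyclotomic fields.
\end{rmk}

\section{Proof of the triality theorem}\label{pftriality}
We begin with the form in which we use the theory of Hodge loci. We then bound the group of $V$ from above, compute the monodromy and period dimension, and finally locate the triality groups inside $F_4$.

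\begin{prop}\label{loci}
Let $\mathbb{V}$ be a family of motives of weight zero over $S$, of period dimension $d$. Suppose that its monodromy group and its generic Mumford--Tate group are the same almost $\Q$-simple group $G$, with Mumford--Tate domain $D$. Let $M \subsetneq G$ be an almost $\Q$-simple subgroup. Suppose that the set $D_M$ of $h \in D$ factoring through $M_{\RR}$ is non-empty, of pure codimension $c < d$. Then the subvarieties $Z \subset S$ over which the monodromy group and the generic Mumford--Tate group are both a $G(\Q)$-conjugate of $M$ have analytically dense union.
\end{prop}
\begin{proof}
Each component of $D_M$ is an orbit of $M(\RR)^+$. The Mumford--Tate group of a very general point of it is a non-trivial connected normal subgroup of $M$, hence is $M$. So the components define Hodge sub-data.

We apply \cite[Theorem 1.9(ii)]{KU}. Under our hypotheses, it concerns the irreducible components $Z$ of the loci where the Mumford--Tate group lies in a $G(\Q)$-conjugate of $M$, and asserts that the typical ones have analytically dense union. Here $Z$ is \emph{typical} if its period dimension is at most $d - \mr{codim}\, D_Z$, where $D_Z \subset D$ is the domain of its generic Mumford--Tate group $M_Z$.

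Take a typical $Z$ meeting the open set where the period map has rank $d$, and conjugate so that $M_Z \subset M$. Locally the period image of $Z$ is a component of the intersection of $D_M$ with a $d$-dimensional submanifold of $D$. Its dimension is therefore at least $d - c > 0$. Typicality now gives $\mr{codim}\, D_Z \leq c$. So $D_Z$ is open in $D_M$, and $M_Z = M$. The monodromy group over the smooth locus of $Z$ is non-trivial and normal in $M$, so it too is $M$.
\end{proof}

We return to Notation \ref{cubic}. For $x \in A[2]$ put $q(x) = \mr{mult}_x \Theta - \mr{mult}_0 \Theta \bmod 2$. As for any symmetric theta divisor, $q$ is a quadratic form with polar form $\langle\ ,\ \rangle$, and $2^4(2^5 - 1) = 496$ points of $A[2]$ have odd multiplicity. In our case $q(x) = 0$ if and only if $x \in \Theta$. Thus $q(\eta) = 0$ and $\sum_x (-1)^{q(x)} = 496 - 528 = -32$. Since $\eta \neq 0$, it follows that
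\begin{equation}\label{gauss}
\sum_{x \in A[2] \cap \Theta} (-1)^{\langle \eta, x \rangle} = \frac12 \sum_{x \in A[2]} (-1)^{q(x) + \langle \eta, x \rangle} = \frac12 \sum_{x \in A[2]} (-1)^{q(x + \eta)} = -16.
\end{equation}

\begin{prop}\label{upper}
For every $(Y, \eta)$, the motive $V$ has Hodge numbers $(6, 15, 6)$. There is a canonical subgroup $G \subset \SO(V)$, split of type $F_4$ over $\Q$, which is the common stabilizer of a set of algebraic tensors. As a representation of $G$, the space $V$ is the sum of the trivial and the $26$-dimensional representations. The Hodge cocharacter is conjugate to the coroot of the highest root of $G$.
\end{prop}
\begin{proof}
A non-trivial character of $\pi_1(A)$ has no cohomology, so $H^0(F, L) = H^1(F, L) = 0$ by Notation \ref{cubic}. By duality, $H^*(F, L)$ is concentrated in degree two. The two Euler characteristics of $F$ now give the Hodge numbers.

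\emph{Step 1: a Lie algebra of type $E_6$.} Write $\delta_X$ for the intersection complex of a subvariety $X \subset A$. Let $\mathcal{C}$ be the category of direct summands of finite sums of convolution products of copies of $\delta_F$ and $\delta_{-F}$, with complex coefficients. Its quotient by the summands of Euler characteristic zero is a semisimple Tannakian category \cite{KW}. Kr\"amer's theorem \cite{Kr} says that, for a suitable translate of $F$, its group is the simply connected group $E_6$. The objects $\delta_F$ and $\delta_{-F}$ correspond to the two dual $27$-dimensional representations, and $\delta_\Theta$ to the adjoint representation.

By the K\"unneth formula, $\omega(P) = H^*(A, P \otimes L)$ is a tensor functor on $\mathcal{C}$ with values concentrated in degree zero. Twisting by $L$ does not change Euler characteristics, so $\omega$ kills every summand of Euler characteristic zero. Hence $\omega$ is a fibre functor on the quotient. We have $\delta_F * \delta_{-F} = R\partial_* \CC[4]$ and $\partial^* L = L \boxtimes L$. Ignoring Tate twists, this gives
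\[
\omega(\delta_F * \delta_{-F}) = H^4(F \times F, L \boxtimes L)_{\CC} = V_{\CC} \otimes V_{\CC} = \End(V_{\CC}).
\]
The last identification uses the cup product. It agrees up to a scalar with the one given by duality in $\mathcal{C}$, since the evaluation map to $\delta_0$ is integration over the diagonal $\partial^{-1}(0)$. The complex $R\partial_* \Q[4]$ contains $\delta_\Theta$ exactly once as a summand. Since $27 \otimes 27^\vee = 1 + 78 + 650$, the subspace
\[
\mf{e} = H^0(A, \delta_\Theta \otimes L) \subset \End(V)
\]
is a Lie subalgebra of type $E_6$, defined over $\Q$.

\emph{Step 2: algebraicity.} The map $\partial \colon F \times F \to \Theta$ is semismall. Indeed, it is generically finite, so its fibres of positive dimension lie over a set of dimension at most two. A two-dimensional fibre over $x$ would give $F + x = F$, hence $\Theta + x = \Theta$, hence $x = 0$. It follows that $\End(R\partial_* \Q[4])$ is spanned by the classes of the four-dimensional components of $(F \times F) \times_\Theta (F \times F)$ \cite[\S\S 8.6, 8.9]{ChG}. On this fibre product the two pull-backs of $\partial^* L$ are identified, so the components lift to correspondences on $\widetilde{F} \times \widetilde{F}$. Thus the projector of $V \otimes V$ onto $\mf{e}$ is algebraic.

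\emph{Step 3: a trace.} Let $\tau$ be the exchange of factors on $V \otimes V$. On $\End(V)$ it is the adjoint with respect to the cup product. It is induced by the exchange of factors on $F \times F$, which covers $-1$ on $A$. The corresponding lift of $-1$ to $L$ is the identity on the fibre at $0$, and so acts by $(-1)^{\langle \eta, x \rangle}$ on the fibre at $x \in A[2]$. The summand $\delta_\Theta$ is preserved and carries the natural action of $-1$, because generically it is the subsheaf of constants.

By the Lefschetz formula for an involution, the trace of $\tau$ on $\mf{e}$ is the sum of its traces on the stalks of $\delta_\Theta \otimes L$ at the points of $A[2] \cap \Theta$. A point $x \neq 0$ is smooth and contributes $(-1)^{\langle \eta, x \rangle}$. Blowing up $0$ resolves $\Theta$, with exceptional divisor $Y$, on which $-1$ acts trivially. The stalk at $0$ is the primitive cohomology $H^0(Y) \oplus H^3(Y)$, in degrees $-4$ and $-1$, so it contributes $1 - 10$. By \eqref{gauss},
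\[
\mr{tr}(\tau \mid \mf{e}) = (-16 - 1) + (1 - 10) = -26.
\]
So the involution $-\tau$ of the Lie algebra $\mf{e}$ has a fixed subalgebra $\mf{f} = \mf{e} \cap \mf{so}(V)$ of dimension $(78 + 26)/2 = 52$. The fixed subalgebras of involutions of $E_6$ have dimension $36$, $38$, $46$ or $52$. In the last case the involution is outer, $\mf{f}$ has type $F_4$, the $\mf{f}$-module $\mf{e}/\mf{f}$ is irreducible, and $V = 1 + 26$. Let $G \subset \SO(V)$ be the connected group with Lie algebra $\mf{f}$.

\emph{Step 4: the stabilizer.} Suppose that $g \in \mr{O}(V_{\CC})$ normalizes $\mf{e}$. It induces an inner automorphism of $\mf{e}$, because the $\mf{e}$-module $V$ is not self-dual. It preserves $\mf{f}$, and after multiplying by an element of $G$ we may assume that it centralizes $\mf{f}$. It then acts on $\mf{e}$ as $1$ or $-\tau$, and the latter is outer. So $g = \pm 1$ by Schur's lemma. Hence the cup product and the projector onto $\mf{e}$ have common stabilizer $G \times \{\pm 1\}$. In particular $\MT(V) \subset G$. A non-zero $G$-fixed vector is therefore a Hodge class, and so a divisor class. Adding it to our two tensors cuts the stabilizer down to $G$.

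\emph{Step 5: the rational form.} The non-zero weights of $G$ on $V$ are the short roots, and the Hodge cocharacter $\mu$ has weights $0, \pm 1$ on $V$. The highest short root is $\alpha_1 + 2\alpha_2 + 3\alpha_3 + 2\alpha_4$. So the dominant conjugate of $\mu$ is the first fundamental coweight, which is the coroot of the highest root. It grades $\mf{f}_{\CC}$ with dimensions $(1, 14, 22, 14, 1)$. The Cartan involution $\mu(-1)$ thus has a $(-1)$-eigenspace of dimension $28$, so $G_{\RR}$ is split. Exceptional Jordan algebras over $\Q$, or equivalently groups of type $F_4$, are determined by their base change to $\RR$ \cite{AJ}. Hence $G$ is split.
\end{proof}

We now put these motives in a family. Fix a line $l_0 \subset \PP^4$, and let $B$ be the space of cubic forms vanishing on $l_0$. The pairs $(Y, \eta)$ with $Y \in B$ smooth form a finite \'etale cover of an open subset of $B$. Let $S$ be a connected component of this cover; it dominates the moduli space of cubic threefolds. The line $l_0$ gives a section of the family of Fano surfaces. The double covers $\widetilde{F}$, trivialized along this section, form a smooth projective family over $S$. We obtain a family of motives $\mathbb{V}$, whose monodromy group $H$ lies in $G$.

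Suppose that $Y_0 \in B$ has a single node, not on $l_0$. Let $v \in \Lambda$ be the vanishing cycle on a nearby smooth cubic $Y$. It is primitive, and the transvection in $v$ preserves $q$, so $q(v) = 1$.

\begin{lemma}\label{nodal}
Suppose that $(Y, \eta) \in S$, and that $\langle \eta, v \rangle = 0$ in $\Z/2$. Then the local monodromy of $\mathbb{V}$ at $Y_0$ is unipotent, and its logarithm $N$ satisfies $N^2 = 0$ and has rank $6$. The centralizer of $N$ in $H$ acts on $\im N$ through a group containing $\mr{Sp}_6$. The period dimension of $\mathbb{V}$ is at least $7$.
\end{lemma}
\begin{proof}
We recall the degeneration from \cite[\S\S 7--9]{CG} and \cite{GK}. In suitable coordinates $Y_0$ has equation $x_0 Q + K = 0$, where $Q$ is a smooth quadric in $\PP^3$ and $C = \{Q = K = 0\}$ is a smooth curve of genus four. The Fano surface $F_0$ has normal crossings. It is obtained from the symmetric square $C^{(2)}$ by identifying two disjoint copies of $C$, embedded by taking residual divisors in the two trigonal pencils. Over a disc transverse to the discriminant, the total space of the Fano surfaces is smooth. We have $H^1(F_0, \Z) = v^\perp$, and pull-back to $C^{(2)}$ identifies $v^\perp/\Z v$ with $H^1(C, \Z)$.

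Since $\eta$ is orthogonal to $v$, the local system $L$ extends over $F_0$. Since $q(\eta) \neq q(v)$, the class of $\eta$ in $H^1(C, \Z/2)$ is non-zero. Let $L_C$ be the corresponding local system on $C$; it is also the restriction of $L$ to the double curve. The cohomology of $(C, L_C)$ is concentrated in degree one, where it has dimension $6$. That of $(C^{(2)}, L)$ is $\wedge^2 H^1(C, L_C)$, in degree two. The weight spectral sequence therefore shows that the limit of $H^2(F, L)$ has graded pieces
\[
H^1(C, L_C), \qquad \wedge^2 H^1(C, L_C), \qquad H^1(C, L_C)(-1).
\]
So $N^2 = 0$, and $\im N = H^1(C, L_C)$ is the first cohomology of the Prym variety of $(C, L_C)$.

As $Y_0$ moves in the discriminant, $C$ moves through an open subset of the moduli space of curves of genus four. The Prym map from double covers in genus four to the moduli space of abelian threefolds is dominant \cite{Be1}. So the variation $H^1(C, L_C)$, on a finite cover of the one-nodal locus, has period dimension $6$ and monodromy group $\mr{Sp}_6$. Loops in that locus lift to a punctured tubular neighbourhood, where they commute with the loop around the discriminant. This proves the claim about the centralizer.

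Finally, take a general nearby point of the discriminant, with local equation $t = 0$. By the nilpotent orbit theorem, the differential of the period map extends to the logarithmic tangent bundle. At $t = 0$, the field $t\, \partial/\partial t$ moves the limit Hodge filtration by a non-zero multiple of $N$. This motion is non-zero, because $N \neq 0$ has type $(-1, -1)$, but it does not move the induced filtration on $\im N$. The vector fields along the discriminant move the latter in six independent directions. So the extended differential has rank at least $7$ at this point, and hence at nearby points of $S$.
\end{proof}

\begin{prop}\label{F4}
For a suitable component $S$, the family $\mathbb{V}$ has monodromy group $G$, generic Mumford--Tate group $G$, and period dimension $7$.
\end{prop}
\begin{proof}
Take a cubic $x_0 Q + K$ for which $Q$ is smooth and $\{Q = K = 0\}$ is an irreducible curve with one node. This cubic has exactly two nodes, and we may assume that it contains $l_0$ and that $l_0$ misses them. Nearby, the discriminant has two transverse branches. Their vanishing cycles $v$ and $w$ are orthogonal, where $v$ belongs to the node $(1:0:0:0:0)$. Along the branch for $v$, the curve $C$ acquires a node, and the vanishing loop is non-separating with class $\pm w \in v^\perp/\Z v$.

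Choose $\eta \in \Lambda/2\Lambda$ orthogonal to $v$ and $w$ and not in their span. Replacing $\eta$ by $\eta + v$ if necessary, we arrange that $q(\eta) = 0$. Let $S$ be the resulting component. Lemma \ref{nodal} applies to both branches and gives commuting elements $N_v$, $N_w$ of $\mf{h} = \mr{Lie}(H)_{\CC}$. The local system $L_C$ is trivial on the vanishing loop and non-trivial on its complement, so this loop has non-zero class in $H_1(C, L_C)$. By the Picard--Lefschetz formula, $N_w$ acts non-trivially on $H^1(C, L_C) = \im N_v$. That is,
\begin{equation}\label{product}
N_w N_v \neq 0.
\end{equation}

Let $N$ be either $N_v$ or $N_w$, and choose a subalgebra $\mf{s} \cong \mf{sl}_2$ of $\mf{h}$ containing $N$. The centralizer of $\mf{s}$ in $\mf{h}$ is a Levi factor of the centralizer of $N$, so it contains $\mf{sp}_6$ by Lemma \ref{nodal}. Thus $\mf{h} \supset \mf{s} \times \mf{sp}_6$. This is a subalgebra of type $A_1 \times C_3$ and of full rank in $\mf{f}_{\CC}$, and such a subalgebra is maximal. If $\mf{h} \neq \mf{f}_{\CC}$, then $\mf{s}$ is the unique ideal of type $A_1$ in $\mf{h}$, and it contains both $N_v$ and $N_w$. Commuting elements of $\mf{sl}_2$ are proportional, and $N_v^2 = 0$. This contradicts \eqref{product}.

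Hence $H = G$, and Proposition \ref{upper} shows that $G$ is also the generic Mumford--Tate group. The tangent space to the period image is isotropic for the bracket, which is a symplectic form on the $14$-dimensional space $\mf{f}^{-1,1}$. So the period dimension is exactly $7$.
\end{proof}

Let $J$ be the split exceptional Jordan algebra, consisting of the Hermitian $3 \times 3$ matrices over the split octonions. By Proposition \ref{upper}, we may identify $(G, V)$ with $(\Aut(J), J)$.

\begin{lemma}\label{subgroup}
Every totally real cubic field $E$ embeds in $J$ as a unital subalgebra whose pointwise stabilizer $M \subset G$ is isomorphic to $\Spin_8^E$. Over $\Qb$, both $J/E$ and $\mr{Lie}(G)/\mr{Lie}(M)$ are the sum of the three $8$-dimensional representations of $M$.
\end{lemma}
\begin{proof}
The stabilizer of the diagonal subalgebra $\Q^3 \subset J$ is $\Spin_8 \rtimes S_3$ \cite[\S\S 38--39]{KMRT}. Here $\Spin_8$ fixes the diagonal pointwise, and acts on the three off-diagonal entries by its three $8$-dimensional representations. The weights of these are the short roots of $G$, and the roots of $\Spin_8$ are the long roots. The group $S_3$ permutes rows and columns, so it commutes with the split subgroup $G_2 \subset \Spin_8$ acting on matrix entries.

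Twist by the homomorphism $\mr{Gal}(\Qb/\Q) \to S_3$ that defines $E$. We obtain a form $J'$ of $J$ containing $E$. The pointwise stabilizer $M$ of $E$ is a form of $\Spin_8$ with the required Galois action on its diagram. It still contains the split $G_2$, whose regular unipotent elements are regular in $\Spin_8$. The unique Borel subgroup containing a rational regular unipotent element is defined over $\Q$, so $M$ is quasi-split. Since $E$ is totally real, the twist is trivial over $\RR$. Hence $J' \cong J$ by \cite{AJ}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{triality}]
Let $M \subset G$ be as in Lemma \ref{subgroup}, and let $D$ be the Mumford--Tate domain of the family in Proposition \ref{F4}. The group $M_{\RR} = \Spin(4,4)$ has a compact maximal torus, which is also maximal in $G_{\RR}$. Every $h \in D$ factors through a compact maximal torus of $G_{\RR}$, and all of these are conjugate. So $D_M$ is non-empty.

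At any $h \in D_M$, the codimension of $D_M$ is the dimension of the part of $\mr{Lie}(G)/\mr{Lie}(M)$ on which the Hodge cocharacter has negative weights. By Lemma \ref{subgroup} it may be computed on $V/E$, so it equals $6$. Since $6 < 7$, Proposition \ref{loci} gives a dense collection of subvarieties of $S$ whose monodromy group and generic Mumford--Tate group are conjugate to $M$. Let $V$ be a very general fibre over one of them, so that (4) holds. We may assume that $\MT(V) = M$.

The Hodge classes in $V$ form the subspace $V^M = E$, and they are divisor classes by the Lefschetz $(1,1)$-theorem. Over $\Qb$, their orthogonal complement is a sum of three distinct irreducible representations, permuted by Galois as the embeddings of $E$ are. This gives (3).

The algebraic tensors of Proposition \ref{upper} and these divisor classes have common stabilizer $M$. Hence $M = \MT(V) \subset \Gmot(V) \subset M$, which is (1). The standard conjectures hold for all powers of the surface $\widetilde{F}$ \cite{Kl}. So the homological motives generated by $V$ form a semisimple Tannakian category, and the invariants of its group are exactly the algebraic tensors. That group also lies between $\MT(V)$ and $M$, which gives (2).
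\end{proof}

\section{Proof of the main theorem}
For the remaining groups of type $D_n$, the role of $F_4$ is played by the split group of type $B_n$. Hypergeometric families realize that group \cite{BH}, but with period dimension one, which is too small. We use elliptic surfaces instead. Write $U$ for the hyperbolic plane over $\Q$.

\begin{prop}\label{elliptic}
Let $n \geq 3$, and put $p = \lceil n/2 \rceil$ and $m = 2n + 1 - 2p$. There is a family of motives $V$, in the primitive second cohomology of surfaces, with Hodge numbers $(p, m, p)$ and intersection form $U^n \oplus \langle (-1)^{n+1} 2 \rangle$. It has monodromy group $\SO(V)$ and period dimension at least $m$, and $m > p$.
\end{prop}
\begin{proof}
We have $p \geq 2$, with $m = 2p + 1$ for even $n$ and $m = 2p - 1$ for odd $n$. So $m > p$.

\emph{Step 1: the surfaces.} Let $X \to \PP^1$ be the minimal elliptic surface
\[
y^2 = x^3 + r(t)^4 a(t)\, x + r(t)^5 b(t),
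\]
where $r$, $a$, $b$ are squarefree and pairwise coprime, $\deg r = p$ and $\deg b = p + 1$. Put $\Delta = 4r^2a^3 + 27b^2$. For even $n$ we require $\deg a = 1$ and $\Delta$ squarefree; this holds for general choices. For odd $n$ we require $a$ to be a non-zero constant and $\Delta$ to have one double root and otherwise simple roots. This can be achieved with $a = -3$, for then $\Delta = 27(b - 2r)(b + 2r)$.

There are fibres of type $II^*$ over the roots of $r$. The fibre at infinity has type $III^*$ for even $n$ and type $II^*$ for odd $n$. The other singular fibres have type $I_1$, except for one of type $I_2$ when $n$ is odd. The holomorphic $2$-forms are $g(t)\, dt\, dx/y$ with $\deg g < p$, and $H^2(X, \Z)$ is unimodular of signature $(2p + 1, 10p + 9)$.

Let $V \subset H^2(X, \Q(1))$ be the orthogonal complement of the zero section and the fibre components. Over $\Q$ we have $H^2(X) \cong U^{2p+1} \oplus \langle -1 \rangle^{8p+8}$, and the root lattices satisfy $E_8 \cong \langle 1 \rangle^8 \cong E_7 \oplus \langle 2 \rangle$. Witt cancellation gives $V \cong U^{2p} \oplus \langle -2 \rangle$ for even $n$, and $V \oplus \langle -2 \rangle \cong U^{2p}$ for odd $n$. So $V$ has the stated form and Hodge numbers. We write its Hodge components without the Tate twist, as $V^{2,0}$, $V^{1,1}$, $V^{0,2}$.

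\emph{Step 2: the derivative of the period map.} The following computation with Schiffer variations is modelled on the one for generic elliptic surfaces in \cite{SB}. The function $j = 1728 \cdot 4r^2a^3/\Delta$ has degree $2p + 3$ for even $n$ and $2p + 2$ for odd $n$. In both cases the points over $0$, $1728$, $\infty$ contribute $2p + 3$ to its ramification divisor. By Riemann--Hurwitz, the remaining ramification has degree $m$. Any small deformation of $j$ with the same ramification over $0$, $1728$, $\infty$ again comes from a triple $(r, a, b)$. By the Riemann existence theorem, we may therefore assume that there are $m$ further simple critical points $t_1, \dots, t_m$, and we may move their critical values independently. We take as base a smooth connected open subset of the variety of such triples, over which the surfaces $X$ form a smooth projective family.

Move the critical value $s = j(t_i)$ alone. The surface does not change outside the preimage of a small disc around $t_i$. On this disc choose a coordinate $z$ with $j = s + z^2$. Trivialize the local system of first cohomology groups of the fibres, and let $\alpha(j)$ generate its Hodge line. Put $\alpha = \alpha(s)$ and $\alpha' = \alpha'(s)$; then $\langle \alpha, \alpha' \rangle \neq 0$. We regard $2$-forms as $1$-forms on the base with values in the Hodge line. A holomorphic family of holomorphic $2$-forms is then given on the disc by
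\[
\omega_s = d \int_0^z g_s(\zeta)\, \alpha(s + \zeta^2)\, d\zeta.
\]
Its Gauss--Manin derivative is represented by the derivative $\omega^{(i)}$ of $\omega_s$ at fixed $j$. This is a form of the second kind, holomorphic away from the fibre over $t_i$. Since $\partial z/\partial s = -1/2z$ at fixed $j$, on the disc we have $\omega^{(i)} = d\varphi_i$, where
\[
\varphi_i = -\frac{g_s(0)}{2z}\, \alpha + (\text{holomorphic}), \qquad \varphi_i \equiv \frac{g_s(0)}{2}\, \alpha' z + O(z^2) \pmod{\alpha}.
\]
If $g_s(0) = 0$, then $\omega^{(i)}$ is holomorphic. So the derivative $V^{2,0} \to V^{1,1}$ has the form $\omega \mapsto (u_i, \omega)\, e_i$, where $e_i \in V^{1,1}$, and $u_i \in V^{0,2}$ represents evaluation at $t_i$.

Up to a non-zero constant, the cup product of forms of the second kind is the sum of the residues of $\langle \text{local primitive of the first}, \text{second} \rangle$. For $k \neq i$, the form $\omega^{(k)}$ is holomorphic at $t_i$ with value a multiple of $\alpha$. So the residue at $t_i$ vanishes, as does the one at $t_k$ by symmetry. On the other hand,
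\[
\res_{t_i} \langle \varphi_i, d\varphi_i \rangle = -\tfrac12\, g_s(0)^2 \langle \alpha, \alpha' \rangle.
\]
Hence the $e_i$ are pairwise orthogonal and non-isotropic, and so form a basis of $V^{1,1}$. The image of the differential of the period map contains the $m$ linearly independent elements
\[
X_i \in \mf{so}(V_{\CC}), \qquad X_i(x) = (u_i, x)\, e_i - (e_i, x)\, u_i.
\]

\emph{Step 3: monodromy.} Let $\mf{h}$ be the complexified Lie algebra of the monodromy group. By the theorem of the fixed part, the $X_i$ kill all $\mf{h}$-invariant tensors. As $\mf{h}$ is semisimple, they lie in $\mf{h}$.

We claim that $V_{\CC}$ is an irreducible $\mf{h}$-module. Let $\pi$ be an idempotent commuting with $\mf{h}$. It preserves each line $\im X_i^2 = \CC u_i$. Any $p$ of the $m > p$ vectors $u_i$ form a basis of $V^{0,2}$, so $\pi$ is a scalar on $V^{0,2}$. Replacing $\pi$ by $1 - \pi$ if necessary, we may assume that $\im \pi \cap V^{0,2} = 0$. Let $x \in \im \pi$. Applying $X_i^2$ shows that $(u_i, x) = 0$ for all $i$, and then applying $X_i$ shows that $(e_i, x) = 0$ for all $i$. So $x \in V^{0,2}$ and $x = 0$, proving the claim.

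The nilpotent element $X_1$ has a single non-trivial Jordan block, of size three. Complete it to an $\mf{sl}_2$-triple in $\mf{h}$. The semisimple element of the triple grades $V_{\CC}$ as $\CC u \oplus V_0 \oplus \CC u'$, with $u = u_1$. It grades $\mf{h} \subset \wedge^2 V_{\CC}$ as
\[
\mf{h} = (u \wedge W) \oplus \mf{h}_0 \oplus (u' \wedge W')
\]
for some subspaces $W, W' \subset V_0$. Write $X_1 = u \wedge e$ with $e \in W$. The Weyl element of the triple carries $W$ to $W'$ and acts on $V_0$ as the reflection in $e$, so $W' = W$. Then $\CC u \oplus W \oplus \CC u'$ is $\mf{h}$-stable, and so $W = V_0$. Since $u \wedge V_0$ and $u' \wedge V_0$ generate $\mf{so}(V_{\CC})$, we conclude that $\mf{h} = \mf{so}(V_{\CC})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We go through the list at the start of \S\ref{explaining}, showing that each group not of type $E_6$ occurs in a family.

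\emph{Types $A$ and $C$.} The universal abelian varieties give the split groups of type $C_n$, including $A_1$ and $B_2$. A listed group of type $A_n$, $n \geq 2$, is the adjoint group of an indefinite Hermitian space over an imaginary quadratic field. The associated family of abelian varieties of PEL type has monodromy an arithmetic subgroup of the special unitary group. This subgroup is Zariski dense by Borel's density theorem.

\emph{Type $B_n$, $n \geq 3$.} The group $\SO(V)$ of Proposition \ref{elliptic} is split.

\emph{Type $D_n$, $n \geq 4$, without triality.} Take the family of Proposition \ref{elliptic}; its generic Mumford--Tate group is $\SO(V)$. Given a positive rational number $k$, choose $\lambda \in V$ with $(\lambda, \lambda) = -k$. Then
\[
\lambda^\perp \cong U^{n-1} \oplus \langle k, (-1)^{n+1} 2 \rangle,
\]
so $M = \SO(\lambda^\perp)$ is quasi-split of type $D_n$, with splitting field $\Q(\sqrt{(-1)^n 2k})$. As $k$ varies, we obtain every group in question. The real points of $V^{1,1}$ form a negative definite space, and $\SO(V_{\RR})^+$ is transitive on vectors of square $-k$. So $D_M$ is non-empty. Its codimension is $p$, because $\mf{so}(V)/\mr{Lie}(M) \cong \lambda^\perp$. As $p < m$, Proposition \ref{loci} gives a family with monodromy group $M$.

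\emph{The triality groups and $F_4$.} These are Theorem \ref{triality}(4) and Proposition \ref{F4}.

\emph{Types $G_2$, $E_7$ and $E_8$.} For each of these types, Yun \cite[\S\S 1, 4, 5]{Yun} constructs an $\ell$-adic local system on $\PP^1 - \{0, 1, \infty\}$ whose geometric monodromy is Zariski dense in the adjoint group, and whose local monodromy at $1$ is regular unipotent. A direct sum of copies of it, in the quasi-minuscule representation, is the anti-invariant part of the middle compactly supported cohomology of a family of smooth varieties with an involution. This part is pure. Using an equivariant normal crossings compactification over an open subset of the base, we may therefore regard it as a family of motives. Its monodromy group is a $\Q$-form of the adjoint group containing a rational regular unipotent element. It is thus quasi-split, and hence split.
\end{proof}

\end{document}
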